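\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\yy}{\mathbf y}
\newcommand{\UU}{\mathbf U}

\begin{document}
\title{Abstract embeddings of anisotropic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the isotropy hypothesis from the Borel--Tits theorem for
injective homomorphisms of adjoint classical groups in characteristic zero.
Let $G$ be an absolutely simple adjoint group of classical type over an
arbitrary field $k$ of characteristic zero. We prove that every embedding of
$G(k)$ as a Zariski-dense subgroup of an absolutely simple adjoint group in
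characteristic zero is a field embedding followed by an isomorphism of
algebraic groups. The result includes the unitary and orthogonal groups of
division algebras with involution, and nothing is assumed about the type or
the dimension of the target.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ and $G'$ be absolutely simple adjoint groups over infinite fields $k$
and $K$. The basic question on abstract homomorphisms is whether a homomorphism
$G(k)\to G'(K)$ with Zariski-dense image comes from a homomorphism of fields and
a morphism of algebraic groups. For $k$-isotropic $G$ this was settled by Borel
and Tits \cite{BT}. They recover the field from unipotent subgroups, as does the
later work on non-reductive targets \cite{Ra,RR}.

For anisotropic $G$ there are no such subgroups. Results are available when the
field supplies a substitute: topology for compact Lie groups \cite{vdW}, and
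arithmetic over global fields \cite{M}. Chatterjee \cite{Ch}, who stresses how
little is known in the anisotropic case, uses divisibility to show that
homomorphisms from ${\rm SL}_1(D)$ over an $l$-adic field to $p$-adic algebraic
groups have finite image when $l\ne p$. The work closest to ours is that of
Weisfeiler. He treated monomorphisms of forms of ${\rm PGL}_2$ \cite{W1}, groups
over real closed fields \cite{W2}, and isomorphisms of groups split by a
quadratic extension \cite{W3}; see also his survey \cite{W4}. Those groups have
many subgroups of type $A_1$. In contrast, the projective unitary group of a
division algebra may have no proper connected $k$-subgroups other than tori.

We treat all classical groups over all fields of characteristic zero. As usual,
\emph{classical} means of type $A$, $B$, $C$ or $D$, triality forms excepted.
Such an adjoint group is ${\rm Aut}(A,*)^0$ for a central simple algebra with
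involution $(A,*)$. Let $PU$ be the normal subgroup of $G(k)$ consisting of the
elements which are conjugations by unitary elements of $A$. See \S2 for the
remaining notation.

\begin{thm}\label{main}
Let $k$ and $K$ be fields of characteristic zero. Let $G$ be an absolutely
simple adjoint $k$-group of classical type, and let $\Gamma$ be a group with
$PU\subset\Gamma\subset G(k)$. Let $G'$ be any absolutely simple adjoint
$K$-group, and let $\phi:\Gamma\to G'(K)$ be an injective homomorphism with
Zariski-dense image. Then there are a unique field embedding $\psi:k\to K$ and a
unique $K$-isomorphism $\iota:{}^\psi G\to G'$ such that
$\phi=\iota\circ\psi^0$ on $\Gamma$.
\end{thm}

The next result allows non-reductive targets. It is an anisotropic counterpart
of \cite[Proposition 5.1]{Ch}.

\begin{cor}\label{cor}
Let $k,K,G,\Gamma$ be as above. Let $\phi:\Gamma\to{\rm GL}_n(K)$ be a faithful
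representation whose image has connected Zariski closure $H$. Then there are a
finite extension $K'$ of $K$, an embedding $\psi:k\to K'$ and a surjective
$K$-homomorphism $H\to{\mathcal R}_{K'/K}({}^\psi G)$ whose composite with
$\phi$ is $\psi^0$. In particular, there is no such representation unless $k$
embeds in a finite extension of $K$.
\end{cor}

Injectivity cannot be dropped from Theorem \ref{main}, as the reduction map
${\rm SO}_3(\mathbb R((t)))={\rm SO}_3(\mathbb R[[t]])\to{\rm SO}_3(\mathbb R)$
shows. We do not prove that all non-injective examples come from valuations.
Nor do we treat exceptional groups, positive characteristic, or homomorphisms
defined only on a smaller subgroup such as the image of a spin group.

Our substitute for a root subgroup is the curve
$\tau\mapsto(u+\tau)(1+\tau u)^{-1}$ through a unitary element $u$. These curves
satisfy a commutation identity, Lemma \ref{identity}, which is a matrix
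refactorization of the kind used to construct Yang--Baxter maps \cite{V}. The
main work is to show that this identity forces their images in $G'$ to be
rational curves parametrized by a field embedding. In higher rank the proof
uses Goldman's twist flows \cite{G}, in the spirit of \cite{GX}. An induction
modelled on Schur's algorithm for Blaschke products then relates the eigenvalues
of $\phi(u)$ to those of $u$.

Section 2 contains notation and a first reduction. In \S3 we prove the
commutation identity and state the key Proposition \ref{key}. That proposition
is proved in \S4 when $G'$ has rank one and in \S5 otherwise. Theorem \ref{main}
and Corollary \ref{cor} are deduced in \S6.

\section{Notation and background}

All fields have characteristic zero, and \emph{almost all} means all but
finitely many. For an embedding $\psi:k\to K$ we write ${}^\psi G$ for the base
change of $G$ and $\psi^0:G(k)\to{}^\psi G(K)$ for the natural map. If $B$ is a
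rational function over $k$, then $B^\psi$ is obtained by applying $\psi$ to its
coefficients. Weil restriction is denoted by $\mathcal R$.

We refer to \cite{KMRT} for algebras with involution. Write
$G={\rm Aut}(A,*)^0$, where the centre of $A$ is $k$ or a quadratic \'etale
$k$-algebra. Let $\UU$ be the $k$-group of elements $u$ with $u^*u=1$ and
${\rm Int}(u)\in G$, and put $U=\UU(k)$. Over $\bar k$ the group $\UU$ is
${\rm GL}_n$, ${\rm Sp}_{2n}$, ${\rm SO}_{2n}$ or ${\rm O}_{2n+1}$, and $G$ is
its quotient by the centre. The group $U$ is Zariski dense in $\UU$, by the
Cayley transform, and its image in $G(k)$ is $PU$. If $G$ is anisotropic, all
elements of $U$ are semisimple, and one of the following holds:
\begin{itemize}
\item $A=D\times D^{\rm op}$ and $U=D^\times$ for a division algebra $D$;
\item $A$ is simple and $x^*x\neq0$ for all non-zero $x\in A$.
\end{itemize}

In a simple adjoint group, a non-trivial subgroup normalized by a dense subgroup
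is itself dense. We use this without further comment.

\begin{thm}[Borel--Tits {\cite[Theorem A]{BT}}]\label{BT}
Let $G$ and $G'$ be absolutely simple adjoint groups over $k$ and $K$, with $G$
isotropic. Let $\Gamma\subset G(k)$ be a subgroup containing the group $G(k)^+$
generated by the unipotent elements. If $\phi:\Gamma\to G'(K)$ is a homomorphism
and $\phi(G(k)^+)$ is dense, then $\phi=\iota\circ\psi^0$ for a unique embedding
$\psi:k\to K$ and a unique $K$-isomorphism $\iota:{}^\psi G\to G'$.
\end{thm}

This gives Theorem \ref{main} for isotropic $G$. In \S\S3--5 we therefore assume
that \emph{$G$ is anisotropic, $K$ is algebraically closed, and
$\phi:U\to G'(K)$ is a homomorphism with dense image whose kernel is the centre
of $U$}.

\section{Preliminary results}

For $\tau\in\mathbb P^1(k)\setminus\{\pm1\}$ put
\[
m_\tau(X)=\frac{X+\tau}{1+\tau X},\qquad\text{and let}\qquad
a\oplus b=\frac{a+b}{1+ab}.
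\]
Then $m_a\circ m_b=m_{a\oplus b}$, $m_{1/\tau}(X)=m_\tau(1/X)=1/m_\tau(X)$ and
$m_\tau(-X)=-m_{-\tau}(X)$. The coordinate $\lambda=(1-\tau)/(1+\tau)$ turns
$\oplus$ into the multiplication of $k^\times$. We also put
$\Lambda=\{\tau\in k^\times:\tau^4\ne1\}$.

Let $u\in U$ be non-central. Then $u+\tau$ is invertible for
$\tau\in k\setminus\{\pm1\}$. This is clear if $U=D^\times$. In the other case
$ux=-\tau x$ gives $x^*x=\tau^2x^*x$, so $x=0$. Thus $m_\tau(u)$ is defined. It
is unitary and is joined to $u$ by a curve, so it lies in $U$. It is
non-central, since $m_{-\tau}$ takes it back to $u$.

\begin{lemma}\label{fibres}
Let $u\in U$ be non-central with $u^2\ne1$, and put $F(\tau)=\phi(m_\tau u)$.
\begin{enumerate}
\item The fibres of $F$ have at most two elements.
\item For $\kappa\neq0,\pm1$, the map $\tau\mapsto F(\tau)F(\kappa\tau)^{-1}$
has finite fibres.
\item If $\phi(u)$ has infinite order and $\kappa\ne0$, the map
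$\tau\mapsto F(\tau)F(\kappa/\tau)^{-1}$ has finite fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $\phi$ by the projection $U\to G(k)$, which has the same kernel.
The maps are then rational. Choose eigenvalues $x\ne x'$ of $u$ with
$x\ne\pm1$. The function $q(\tau)=m_\tau(x)/m_\tau(x')$ has degree $1$ or $2$,
which gives (1). If $q(\tau)/q(\kappa\tau)$ is constant, it equals $1$, and so
$\kappa^2=1$. This gives (2). The map in (3) takes the distinct values $u^2$ and
$u^{-2}$ at $0$ and $\infty$.
\end{proof}

\begin{lemma}\label{identity}
Let $\rho,\sigma,\tau\in k\setminus\{0,\pm1\}$ with $\tau=-\rho\sigma$. Let
$b,u\in U$ be non-central, put $b'=m_\sigma(b)$ and $u'=m_\tau(u)$, and suppose
that $bu$ and $b'u'$ are non-central. Then
\[
b\,m_\rho(b'u')=m_\tau\bigl(b'\,m_\rho(bu)\bigr).
\]
In particular, $b\,m_\rho(b'u')$ commutes with $b'\,m_\rho(bu)$.
\end{lemma}

\begin{proof}
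Put $M_t=\left(\begin{smallmatrix}1&t\\t&1\end{smallmatrix}\right)$ and
$D_b={\rm diag}(b,1)$. Since $b$ and $b'$ commute and
$\rho b'+\tau=\tau bb'+\rho b$, we have
\[
M_\tau D_{b'}M_\rho D_b=D_bM_\rho D_{b'}M_\tau .
\]
Apply both sides to the column $(u,1)^t$, and divide the first entry on the
right by the second. The second entry is invertible, as one sees from the
right-hand side.
\end{proof}

\begin{lemma}\label{ring}
Let $\psi:k^\times\to K^\times$ be an injective homomorphism such that
$\psi(a\oplus b)=\psi(a)\oplus\psi(b)$ whenever $a,b,a\oplus b\in\Lambda$. Then
$\psi$, extended by $\psi(0)=0$, is a field embedding.
\end{lemma}

\begin{proof}
We have $\psi(-1)=-1$. Put $r(t)=\psi(1+t)/(1+\psi(t))$ for $t\ne0,-1$. The
hypothesis says that $r(b/a)=r(ab)$. So for each $t$ we have $r(t)=r(ta^2)$ for
almost all $a$, and hence $r(t)$ depends only on the square class of $t$.

Let $a+b+c=0$ with $abc\ne0$. Then
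\[
\psi(a)+\psi(b)+\psi(c)=\psi(c)\bigl(1-r(b/a)^{-1}\bigr)
=\psi(a)\bigl(1-r(b/c)^{-1}\bigr).
\]
Suppose this is non-zero. Apply the same formula to $(ax^2,by^2,cz^2)$, where
$ax^2+by^2+cz^2=0$ and $xyz\ne0$. It gives $\psi(z^2/x^2)=1$. But this smooth
conic contains $(1,1,1)$ and so has infinitely many $k$-points, which
contradicts injectivity. Hence $\psi$ is additive.
\end{proof}

We call $u\in U$ \emph{regular} if $u^2\ne1$, the element $\phi(u)$ is regular
semisimple, and the maximal torus containing $\phi(u)$ contains every
$\phi(m_\tau u)$. The last condition is automatic if the centralizer of
$\phi(u)$ is a torus. The next two sections prove the following.

\begin{prop}\label{key}
There is a field embedding $\psi:k\to K$ with this property. For every regular
$u\in U$ and every root $\alpha$ of the maximal torus containing $\phi(u)$,
there are $x,x'\in K^\times$ such that
\[
\alpha\bigl(\phi(m_\tau u)\bigr)=\frac{m_{\psi(\tau)}(x)}{m_{\psi(\tau)}(x')}
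\qquad\text{for all }\tau\in k\setminus\{\pm1\}.
\]
\end{prop}

\section{Homomorphisms to groups of rank one}

\begin{proof}[Proof of Proposition \ref{key} for $G'={\rm PGL}_2$]
Let $u$ be regular. There is a traceless matrix $\xi$ with $\xi^2=1$ such that
$\phi(m_\tau u)$ is represented by $e(\tau)+\xi$ with $e(\tau)\in K$. We have
$e(1/\tau)=-e(\tau)$. Let $\mathcal E$ be the $K$-span of all the functions $e$
obtained in this way. Regarded as a space of functions of $\lambda\in k^\times$,
it is stable under translations (replace $u$ by $m_a u$) and under inversion
(replace $u$ by $-u$).

\emph{Step 1: a functional equation.} Let $b$ be another regular element, with
$\phi(m_\sigma b)$ represented by $d(\sigma)+\eta$. After conjugating $b$ we may
assume that $\xi\notin K[\eta]$.

For non-central $v\in U$, lifts of $\phi(v)$ and $\phi(m_\tau v)$ to
${\rm GL}_2$ commute. Otherwise these elements would be distinct involutions, so
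$v^2$ and $m_\tau(v)^2$ would be central. Then $m_\tau(v)=s+tv$ with $s,t$
central and $st=0$, so $\phi(m_\tau v)\in\{1,\phi(v)\}$, a contradiction.

In the situation of Lemma \ref{identity}, represent the images of $b,b',u,u'$ by
$g=d+\eta$, $g'=d'+\eta$, $f=e+\xi$, $f'=e'+\xi$. By the preceding paragraph, the
images of $m_\rho(bu)$ and $m_\rho(b'u')$ are represented by $gf+c$ and
$g'f'+c'$ for unique $c,c'\in K$. For the same reason
$g(g'f'+c')=s\,g'(gf+c)+t$ with $s,t\in K$. Working modulo the subspace
$K[\eta]$ gives $s=1$. The coefficient of $\eta$ then gives
\[
c'-c=(d+d')(e-e').
\]
Take two pairs with $\tau_i=-\rho\sigma_i$, and sum this relation around the
square with vertices $(b,u)$, $(m_{\sigma_i}b,m_{\tau_i}u)$ and
$(m_{\sigma_1\oplus\sigma_2}b,m_{\tau_1\oplus\tau_2}u)$. We obtain
\[
\bigl(e(0)-e(\tau_1\oplus\tau_2)\bigr)\bigl(d(\sigma_1)-d(\sigma_2)\bigr)
=\bigl(e(\tau_1)-e(\tau_2)\bigr)\bigl(d(0)-d(\sigma_1\oplus\sigma_2)\bigr).
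\]
This holds whenever $\tau_1/\tau_2=\sigma_1/\sigma_2$ and
$\tau_2\ne\pm\sigma_2$. For a fixed ratio $t\ne\pm1$, Lemma \ref{fibres}(2) gives
$d(t\sigma)\neq d(\sigma)$ for almost all $\sigma$. Hence there is a function
$R$ such that
\begin{equation}\label{rec}
e(0)-e(\tau_1\oplus\tau_2)=R(\tau_1/\tau_2)\bigl(e(\tau_1)-e(\tau_2)\bigr)
\end{equation}
for all $e\in\mathcal E$ and all $\tau_1,\tau_2\in k\setminus\{0,\pm1\}$ with
$\tau_1\ne\pm\tau_2$.

\emph{Step 2: $\dim\mathcal E\le2$.} Add to \eqref{rec} the same equation with
$1/\tau_2$ in place of $\tau_2$. This gives
\[
2e(0)=R(\tau_1/\tau_2)\bigl(e(\tau_1)-e(\tau_2)\bigr)
+R(\tau_1\tau_2)\bigl(e(\tau_1)+e(\tau_2)\bigr).
\]
Take $\tau_1=1/3$, that is, $\lambda_1=1/2$. If the two values of $R$ were
equal, translation by $1/2$ would act on $\mathcal E$ as a scalar. By stability
under inversion, translation by $2$ would act as the same scalar. Translation by
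$4$ would then be trivial, contrary to Lemma \ref{fibres}(1). So $e(0)$ and
$e(\tau_1)$ determine $e$ outside a fixed finite set. A finite-dimensional
translation-invariant space contains no non-zero function of finite support, so
$\dim\mathcal E\le 2$.

\emph{Step 3: the embedding.} The translations have a common eigenvector, so
$\mathcal E$ contains a character $\Psi$ of $\lambda$. Every such character
takes the value $-1$ at $\lambda=-1$.

Suppose that all characters in $\mathcal E$ are quadratic. By Lemma
\ref{fibres}(1), $\mathcal E$ is then spanned by $\Psi$ and $\Psi l$, where
$l:k^\times\to K$ is a homomorphism to the additive group with kernel
$\{\pm1\}$. Applying \eqref{rec} to these two functions shows that
$R(\tau_1/\tau_2)=\pm1$ exactly when $\Psi$ has different values at the points
$\tau_1$ and $\tau_2$. The pair $(2,1/2)$ gives $R(4)=\pm1$. The pairs $(8,4)$
and $(4,2)$ have the same ratio, so $\Psi$ agrees at $\tau=8$ and $\tau=2$, and
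$R(4)\neq\pm1$. This is a contradiction.

Thus $\mathcal E$ is spanned by $\Psi$ and $\Psi^{-1}$ for some character
$\Psi$, and $\Psi$ is injective by Lemma \ref{fibres}(1). Put
$\psi(\tau)=(1-\Psi(\lambda))/(1+\Psi(\lambda))$. Then $\psi$ is injective and
respects $\oplus$. For $e=\Psi$, equation \eqref{rec} reads
\[
R(\tau_1/\tau_2)=\frac{\psi(\tau_2)+\psi(\tau_1)}{\psi(\tau_2)-\psi(\tau_1)} .
\]
So $\psi$ is a constant multiple of a character of $k^\times$. The constant is
$\pm1$ because $\psi(1/\tau)=1/\psi(\tau)$, and we make it $1$ by replacing
$\Psi$ with $\Psi^{-1}$ if necessary. By Lemma \ref{ring}, $\psi$ is a field
embedding.

Finally, for a regular $u$ write $e=a\Psi+c\Psi^{-1}$. The two roots take the
values
\[
\Bigl(\frac{e+1}{e-1}\Bigr)^{\pm1}
=\Bigl(\frac{a\Psi^2+\Psi+c}{a\Psi^2-\Psi+c}\Bigr)^{\pm1}.
\]
This is a product of two factors $(s+t\Psi)/(s-t\Psi)=m_{\psi(\tau)}(x)$, where
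$x=(s+t)/(s-t)$. Here $x\in K^\times$ since $e(0)\ne\pm1$. As
$m_{\psi(\tau)}(x)=1/m_{\psi(\tau)}(1/x)$, the proposition follows.
\end{proof}

\section{Homomorphisms to groups of higher rank}

In this section $G'$ has rank $r\ge2$. Fix a maximal torus $T$ with Weyl group
$W$, and a system of simple roots. Let $Z\subset T$ be the finite group
generated by the elements which are killed by all roots of one length. We write
$f^h=hfh^{-1}$.

Pass to a $|K|^+$-saturated ultrapower $\phi:\widehat U\to G'(\widehat K)$. For
every subfield of $\widehat K$ of cardinality at most $|K|$ containing $K$, some
element of $\phi(\widehat U)$ is a generic point of $G'$ over that subfield.
Lemmas \ref{fibres} and \ref{identity} hold in $\widehat U$. The parameters
$\rho,\sigma,\tau$ will stay in $\Lambda\subset k$.

The \emph{line} of a regular $u\in\widehat U$ is the family
$(\phi(m_\tau u))_{\tau\in\Lambda\cup\{0\}}$. A \emph{form} of $u$ is a conjugate
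of this family with values in $T$. Forms are written $\ff,\bg,\yy$, and their
values at $0$ are $f,g,y$. The group $W$ permutes the forms of $u$ transitively.
Note that $\ff(\tau)$ is not yet known to be regular for any $\tau\ne0$.

\subsection{A trace identity}
Let $g,g',f,f',y,y'$ be the images of the elements $b$, $b'$, $u$, $u'$,
$m_\rho(bu)$, $m_\rho(b'u')$ of Lemma \ref{identity}. Then $y'$ commutes with
$g'f'$ and conjugates $g'y$ to $g'g^{-1}yg$. Write $f^h,f'^h$ in place of $f,f'$,
so that $g,g',f,f'$ may all be taken in $T$. In every representation of $G'$ we
get
\begin{equation}\label{trace}
\tr\bigl(P(g'f'^h)\,g'\,(y-g^{-1}yg)\bigr)=0
\qquad\text{for all polynomials }P .
\end{equation}
We shall extract the leading term of this identity at $h=1$.

For a simple root $\alpha$, fix a positive multiple $\mu_\alpha$ of the
corresponding fundamental weight which is a character of $T$. A \emph{triangle}
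$\theta=(\mu,\alpha,\beta)$ is a $W$-conjugate of a triple
$(\mu_\alpha,\alpha,\beta)$ in which $\alpha,\beta$ are adjacent simple roots.
We call $\mu$ its \emph{apex}, and write $V_\mu$ for the irreducible
representation with extremal weight $\mu$. For $x\in T$ put
\[
x^\theta=\bigl(1,\ \alpha(x)^{-1},\ (\alpha+\beta)(x)^{-1}\bigr).
\]
A triple is \emph{scalar} if its entries are equal, and \emph{regular} if they
are distinct.

\begin{lemma}\label{connect}
Suppose that $x^\theta$ is scalar or regular for every triangle $\theta$ with
apex in $W\mu_\alpha$. Then these triples are all regular or all scalar. In the
second case $x\in Z$.
\end{lemma}

\begin{proof}
Let $S=\{w\in W:(w\alpha)(x)\ne1\}$. For each simple root $\beta$ adjacent to
$\alpha$ we also have $S=\{w:(w\beta)(x)\ne1\}$. So $S$ is stable under right
multiplication by every simple reflection.
\end{proof}

For triples $x,x'$ let $\Delta(x,x')$ be the determinant with columns
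$(1,1,1)^t,x,x'$. If $x$ is regular with non-zero entries and $x'$ is not
scalar, put
\[
p(x,x')=-x_1x_2x_3\,\frac{\Delta(x^{-1},x')}{\Delta(x,x')}\ \in\mathbb P^1 .
\]
Direct computation gives two facts.
\begin{itemize}
\item If $x'$ is regular, then $p(x,x')$ is the pole of the M\"obius map
$x_i\mapsto x_i'$. Hence $p(x,x'^{-1})$ is its zero.
\item If $x'_j=x'_l\ne x'_i$, where $\{i,j,l\}=\{1,2,3\}$, then $p(x,x')=x_i$.
\end{itemize}
For $x,x'\in T$ put $p_\theta(x,x')=p(x^\theta,x'^\theta)$. Equations between
these quantities are read with denominators cleared. They hold trivially if one
of the second arguments is scalar.

\begin{lemma}\label{cubic}
Let $\theta=(\mu,\alpha,\beta)$ be a triangle. Put $h=\exp(\epsilon N)$, where
$N=E_{-\alpha}+E_{-\beta}+E_{\alpha+\beta}$ is a sum of root vectors and
$\epsilon$ is a formal variable. Let $g,g',f,f'\in T$ with $g,f$ regular, and
suppose that distinct weights of $V_\mu$ have distinct values at $gf$. Let
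$y\in\End(V_\mu)[[\epsilon]]$ be a polynomial in $gf^h$, with power series
coefficients, which satisfies \eqref{trace}. Assume that either
\begin{enumerate}
\item[(a)] $y|_{\epsilon=0}$ is the projector onto the weight space of $\mu$, or
\item[(b)] $\mu(g'f')\ne\nu(g'f')$ for all weights $\nu\ne\mu$ of $V_\mu$.
\end{enumerate}
Let $\bar y$ be the triple of eigenvalues of $y|_{\epsilon=0}$ on the weight
spaces of $\mu$, $\mu-\alpha$, $\mu-\alpha-\beta$. Then
\[
p\bigl((gf)^\theta,\bar y\bigr)=p_\theta(g,g'^{-1})\,p_\theta(f,f').
\]
\end{lemma}

\begin{proof}
We first compute in ${\rm GL}_3$, identifying diagonal matrices with triples.
For diagonal $a,b,c,d$, the expression $\tr(ac^hbd^h)-\tr(bc^had^h)$ is
alternating in $(a,b)$ and in $(c,d)$. It vanishes if $a$ or $c$ is scalar. So it
equals $J(h)\Delta(a,b)\Delta(c,d)$, and matrix units show that
\[
J(h)=h_{11}(h^{-1})_{12}h_{22}(h^{-1})_{21}
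-h_{21}(h^{-1})_{11}h_{12}(h^{-1})_{22}.
\]
If $h=\exp(\epsilon N_0)$, where $N_0$ is the cyclic permutation
$e_1\mapsto e_2\mapsto e_3\mapsto e_1$, then
$J(h)=-\epsilon^3+O(\epsilon^4)$.

Put $w=gf^h$ and $w'=g'f'^h$. By Cayley--Hamilton write
$y=a_1w+a_0+a_{-1}w^{-1}$ and $P(w')=c_1w'+c_0+c_{-1}w'^{-1}$. The terms with
$a_0$ and $c_0$ contribute nothing to \eqref{trace}. Neither does the term with
$c_{-1}$, because $g^{-1}yg=f^hy(f^h)^{-1}$. So the left side of \eqref{trace}
equals
\begin{equation}\label{gl3}
J(h)\,c_1\det(g')\bigl[a_{-1}\Delta(g^{-1},g'^{-1})\Delta(f^{-1},f')
-a_1\Delta(g,g'^{-1})\Delta(f,f')\bigr].
\end{equation}
At $h=1$ with $w$ regular, the pair $(a_1,a_{-1})$ is
$(-\Delta(w^{-1},y),\Delta(w,y))$ divided by $\Delta(w,w^{-1})$. The vanishing
of the bracket then means that $p(w,y)=p(g,g'^{-1})p(f,f')$.

Now expand \eqref{trace} in $V_\mu$ in powers of $N$. The terms of degree less
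than $3$ vanish. The coefficient of $\epsilon^3$ is a sum over the cycles of
three weights whose steps are $-\alpha,-\beta,\alpha+\beta$ in some order. A
cycle contributes the trace of the product of the three corresponding blocks of
$N$, multiplied by the coefficient of $\epsilon^3$ in \eqref{gl3}. Here
\eqref{gl3} is formed with the values of the three weights at $g,g',f,f'$.

Let $v\neq 0$ have weight $\mu$. Since $E_{-\beta}$, $E_\beta$ and
$E_{\alpha+\beta}$ kill $v$, the only cycle through $\mu$ is
$(\mu,\mu-\alpha,\mu-\alpha-\beta)$. Its coefficient is non-zero, because
$E_{\alpha+\beta}E_{-\beta}E_{-\alpha}v$ is a non-zero multiple of
$E_\alpha E_{-\alpha}v\ne0$.

In case (a) take $P(X)=X$. Every other cycle has $a_{\pm1}=0$ at $\epsilon=0$.
In case (b) take $P(X)=\prod_{\nu\ne\mu}(X-\nu(g'f'))^3$. At $\epsilon=0$ every
other cycle has $c_1=0$, while the cycle through $\mu$ has $c_1\neq0$. In both
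cases the bracket vanishes for the cycle through $\mu$. The lemma follows, since
$p(x,x')$ is homogeneous of degree $1$ in $x$ and of degree $0$ in $x'$.
\end{proof}

\begin{lemma}\label{irred}
If $g,f,gf\in T$ are regular, then the variety
\[
\mathcal X=\{(h,mT)\in G'\times G'/T:\ m^{-1}gf^hm\text{ is a regular element of }T\}
\]
is geometrically irreducible and \'etale over $G'$.
\end{lemma}

\begin{proof}
It is an \'etale $W$-cover of an open neighbourhood of $1$. So it suffices to
join $(1,T)$ to $(1,s_\alpha T)$ for each root $\alpha$. Restrict $h$ to the
${\rm SL}_2$ attached to $\alpha$, and work in the associated two-dimensional
projective representation, with determinants normalized to $1$. The trace $t$ of
$gf^h$ is a non-constant affine function of $h_{11}h_{22}$. Hence $t^2-4$ is not
a square, and the two eigenlines of $gf^h$ are interchanged by monodromy.
\end{proof}

\subsection{The line of a product}
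We shall use the following observation twice. A closed irreducible subvariety of
$T$ of positive dimension has a point $x$ over a field of Laurent series at
which some character has a pole. After conjugating by $W$, no simple root has
positive valuation at $x$, and some simple root $\alpha$ has a pole. Then
$\nu(x)/\mu_\alpha(x)\to0$ for all weights $\nu\neq\mu_\alpha$ of
$V_{\mu_\alpha}$.

\begin{prop}\label{finite}
Let $\bg,\ff$ be forms of regular elements. Suppose that $f$ is generic in $T$
over $K(\bg)$ and $h$ is generic in $G'$ over $K(\bg,\ff)$. Fix
$\rho\in\Lambda$. Then only finitely many $y$ in the centralizer of $gf^h$
satisfy \eqref{trace} in all representations, for $g'=\bg(\sigma)$,
$f'=\ff(\tau)$ and all $\sigma,\tau\in\Lambda$ with $\tau=-\rho\sigma$.
\end{prop}

\begin{proof}
The solutions form a closed subset of a maximal torus. Suppose it is infinite.
Equation \eqref{trace} is linear in $y$. By the observation above, it is
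therefore satisfied in some $V_\mu$ by the projector $m\pi m^{-1}$, where
$(h,mT)\in\mathcal X$ and $\pi$ projects onto the highest weight space. The point
$(h,mT)$ is generic, so by Lemma \ref{irred} this holds on all of $\mathcal X$,
in particular near $(1,T)$. The same is true after conjugating $\bg$ and $\ff$
independently by elements of $W$. Fix a $W$-orbit $\mathcal O$ of triangles with
apex in $W\mu$. Lemma \ref{cubic}(a) gives
\[
p_{\theta}\bigl(g,\bg(1/\sigma)\bigr)\,
p_{\theta'}\bigl(f,\ff(-\rho\sigma)\bigr)=1
\qquad(\theta,\theta'\in\mathcal O).
\]

From now on we discard finitely many parameters, so that $\bg(\sigma)$ and
$\ff(\tau)$ lie outside $Z$. Each is then non-scalar on some triangle of
$\mathcal O$. It follows that $p_\theta(f,\ff(\tau))$ has a single value
$c(\tau)$ on all the $\theta\in\mathcal O$ where it is defined. Likewise
$p_\theta(g,\bg(\sigma))$ has a single value $d(\sigma)$, and
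\begin{equation}\label{cd}
c(-\rho\sigma)=1/d(1/\sigma)\in\mathbb P^1(K(\bg)).
\end{equation}

Suppose that some $\ff(\tau)^\theta$ is neither scalar nor regular. Then
$c(\tau)$ is an entry of $f^\theta$, and so $c(\tau)=1$ because $f$ is generic.
It follows that every conjugate of $\beta$ kills $\ff(\tau)$, contrary to
$\ff(\tau)\notin Z$. This applies to each orbit $\mathcal O$, so by Lemma
\ref{connect} all the triples $\ff(\tau)^\theta$ are regular.

Let $M$ be the M\"obius map with pole $c(\tau)$, zero $c(1/\tau)$ and $M(1)=1$.
It takes $f^\theta$ to $\ff(\tau)^\theta$ for every $\theta\in\mathcal O$. Using
$\theta$ and $s_\alpha\theta$, we get $M(1/x)=1/M(x)$ for $x=1$ and
$x=\alpha(f)^{\pm1}$. So $M$ commutes with inversion, and $c(1/\tau)=1/c(\tau)$.
In particular $c(\tau)$ determines $M$, and hence determines $\ff(\tau)$ modulo
$Z$.

If $d(\sigma)\ne d(1/\sigma)$, then every non-scalar $\bg(\sigma)^\theta$ is
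regular, and the same argument gives $d(1/\sigma)=1/d(\sigma)$. (If
$\alpha(g)=-1$, the M\"obius map fixes $1$ and $-1$, and again commutes with
inversion.) By \eqref{cd}, for almost all $\tau$ we therefore have
$c(\tau)=c(\rho^2/\tau)$ or $c(\tau)=c(\tau/\rho^2)$. Since $\rho^2\ne\pm1$, this
contradicts Lemma \ref{fibres}.
\end{proof}

Choose $a_1,a_2,\ldots\in\widehat U$ so that $\phi(a_i)$ is generic over the
field generated by $K$ and the forms of $a_1,\dots,a_{i-1}$. Let $L$ be the
algebraic closure of the field generated by $K$ and all these forms. Let $a_0$
be an arbitrary regular element of $U$; its forms are defined over $K$. We call
the $a_i$ \emph{letters}.

A \emph{word} is a product $u_1\cdots u_n$ of $\widehat U$-conjugates of distinct
letters, such that $(\phi(u_1),\dots,\phi(u_n))$ is generic over $L$ in the
product of the corresponding conjugacy classes. Words are regular. A word is
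\emph{long} if $n\ge3(\dim G')^2$. The image of a long word is generic in $G'$
over $L$. Indeed, multiplying a proper irreducible closed subset of $G'$ by a
non-trivial conjugacy class increases its dimension.

\begin{prop}\label{long}
If $\yy$ is a form of a long word, then every $\yy(\rho)$ is algebraic over
$L(y)$.
\end{prop}

\begin{proof}
Write the word as $u_1\cdots u_n$. Put $x_i=\phi(u_i)$ and $w_j=x_1\cdots x_j$,
and let $\Omega$ be the algebraic closure of $L(x_1,\dots,x_n)$.

We claim that the line of $u_1\cdots u_j$ is algebraic over the lines of
$u_1\cdots u_{j-1}$ and $u_j$, and that this remains true after any simultaneous
conjugation. By induction these two lines are in generic relative position. The
one which involves the letter of largest index has its value at $0$ generic over
the forms of the other. So the claim follows from \eqref{trace} and Proposition
\ref{finite}. If the two roles have to be interchanged, we use
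$m_\rho(bu)=b\,m_\rho(ub)\,b^{-1}$.

Let $\mathfrak g={\rm Lie}(G')\otimes\Omega$, with the adjoint action and the
Killing form. Say that an $L$-derivation $\partial$ of $\Omega$ \emph{rotates}
$x\in G'(\Omega)$ by $\xi\in\mathfrak g$ if $\partial x=\xi x-x\xi$. If
$\partial$ rotates $x_i$ by $\xi$, it rotates the line of $u_i$ by $\xi$. If it
rotates the two lines in the claim by $\xi$, it rotates the line of their
product by $\xi$. To see this, adjoin $m$ with $\partial m=\xi m$, conjugate by
$m^{-1}$, and use that elements algebraic over constants are constant.

Let $s\in\Omega$ be a coordinate of $\yy(\rho)$, where $\rho\in\Lambda\cup\{0\}$.
Define $v_i\in\mathfrak g$ by $(v_i,\xi)=\partial s$, where $\partial$ rotates
$x_i$ by $\xi$ and kills the other $x_l$. Rotating all the factors shows that
$\sum v_i=0$. Rotating the first $j$ factors by a vector fixed by $w_j$ kills the
line of $u_1\cdots u_j$, and hence kills $s$. Therefore
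$v_1+\dots+v_j\in(1-w_j)\mathfrak g$.

Define a $\mathfrak g$-valued cocycle on the free group on $x_1,\dots,x_n$ by
\[
z(x_i)=v_i+(1-x_i)\sum_{l>i}v_l .
\]
Then $z(w_j)=\sum_{l\le j}v_l+(1-w_j)\sum_{l>j}v_l$. Hence
$z(w_j)\in(1-w_j)\mathfrak g$ and $z(w_n)=0$.

The move $(u_i,u_{i+1})\mapsto(u_{i+1},u_{i+1}^{-1}u_iu_{i+1})$ gives another
presentation of the same word. It replaces $(v_i,v_{i+1})$ by
\[
\bigl(v_{i+1}+(1-x_{i+1}^{-1})v_i,\ x_{i+1}^{-1}v_i\bigr),
\]
and substitution shows that $z$ is unchanged. Such moves bring any ordered
subproduct $x_I=x_{i_1}\cdots x_{i_j}$, with $i_1<\dots<i_j$, to the front. So
$z(x_I)\in(1-x_I)\mathfrak g$ for all $I$. Consequently the deformation
$\tilde x=(1+\epsilon\,{\rm ad}\,z(x))\Ad x$ over the dual numbers satisfies
$\tr\tilde x_I=\tr\Ad x_I$ for all $I$.

Divide the factors into three consecutive blocks of length at least
$(\dim G')^2$. The ordered subproducts of each block span $\End\mathfrak g$.
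Indeed, a proper subspace containing $1$ is not stable under right
multiplication by a whole non-trivial conjugacy class, so each generic factor
enlarges the span until it is everything.

Choose a basis of subproducts $\Ad x_I$ from the first block, and let $\Theta$ be
the linear map over the dual numbers which sends each of them to $\tilde x_I$.
The trace pairing with the third block shows that $\Theta(\Ad x_I)=\tilde x_I$
for every subproduct of the first two blocks. Hence $\Theta$ is an algebra
automorphism. The trace pairing with the first block then gives the same formula
on the third block. Now $\Theta$ is inner, and $\mathfrak g$ is a direct summand
of the $G'$-module $\End\mathfrak g$. So $z(x)=(1-x)\eta$ for some
$\eta\in\mathfrak g$, and $\eta$ is fixed by $w_n$.

The vector $\eta$ lies in a fixed space of dimension $r$, and it determines the
$v_i$, hence $ds$, linearly. So the coordinates of $\yy$ generate a field of
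transcendence degree at most $r$ over $L$. The coordinates of $y$ already have
transcendence degree $r$.
\end{proof}

Two families are \emph{$L$-equivalent} if their coordinates satisfy the same
polynomial relations over $L$.

\begin{prop}\label{relation}
Let $u$ be a long word, and let $b$ be a word such that the concatenation $bu$
is a word. Let $\bg,\ff,\yy$ be any forms of $b,u,bu$. There is a $T$-valued
family $\bar\yy$, $L$-equivalent to $\yy$ and with $\bar\yy(0)=gf$, such that
\begin{equation}\label{rel}
p_\theta\bigl(gf,\bar\yy(\rho)\bigr)
=p_\theta\bigl(g,\bg(1/\sigma)\bigr)\,p_\theta\bigl(f,\ff(\tau)\bigr)
\end{equation}
for every triangle $\theta$ and all $\rho,\sigma,\tau\in\Lambda$ with
$\tau=-\rho\sigma$, provided that $g'=\bg(\sigma)$ and $f'=\ff(\tau)$ satisfy
condition {\rm(b)} of Lemma \ref{cubic}.
\end{prop}

\begin{proof}
Conjugate so that the three lines are $\bg$, $\ff^h$ and $\yy^m$. Let $F$ be the
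algebraic closure of $L(\bg,\ff)$. The element $f$ is generic over $L(\bg)$, and
by Proposition \ref{long} we may take $(h,mT)$ to be a generic point of
$\mathcal X$ over $F$. Let $O$ be the completed local ring of $\mathcal X_F$ at
$(1,T)$, and embed $F(\mathcal X)(\yy)$ in an algebraic closure of its fraction
field.

The point $y\in T(O)$ reduces to $gf$, which is generic over $L$. So
$L(y)\subset O$. By Hensel's lemma $O$ contains every element algebraic over
$L(y)$, and so $\yy$ takes values in $T(O)$ by Proposition \ref{long}. Let
$\bar\yy$ be its reduction. It is $L$-equivalent to $\yy$, because reduction is
injective on subfields of $O$. Now substitute $h=\exp(\epsilon N)$ in
\eqref{trace} and apply Lemma \ref{cubic}(b). Lagrange interpolation shows that
$\yy(\rho)^m$ is a polynomial in $gf^h$ of the required kind.
\end{proof}

\subsection{Recovering the field}
The next lemma removes the proviso from Proposition \ref{relation}.

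\begin{lemma}\label{regular}
Let $\ff$ be a form of a long word $u$, and let $\kappa\in k\setminus\{0,\pm1\}$.
For almost all $\tau$ the following hold.
\begin{enumerate}
\item $\chi(\ff(\tau))\notin L$ for every non-trivial character $\chi$ of $T$.
\item No root kills $\ff(\tau)f^{\pm1}$ or $\ff(\tau)\ff(\kappa\tau)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the observation preceding Proposition \ref{finite}, each letter has a form
$\bg$ with the following property. There are an irreducible component $C$ of the
closure of $\{\bg(\sigma)\}$ and a simple root $\alpha_0$ such that, for
$\mu=\mu_{\alpha_0}$, the character $\mu-\nu$ is non-constant on $C$ for all
weights $\nu\ne\mu$ of $V_\mu$. Infinitely many letters have the same $\mu$. Let
$b$ be a conjugate of one of them such that $bu$ is a word. We keep this $\bg$
fixed, and let the forms $\ff$ of $u$ and $\yy$ of $bu$ vary.

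Fix $\tau$ with $\ff(\tau)\notin Z$, and a triangle $\theta=(\mu,\alpha,\beta)$.
Choose $\sigma$ with $\bg(\sigma)\in C$ so that:
\begin{itemize}
\item condition (b) holds for $\bg(\sigma^{\pm1})$ and all conjugates of
$\ff(\tau)$ in $T$;
\item $\alpha(\bg(\sigma))\notin\{1,\alpha(g)^{\pm1}\}$;
\item $-\tau\sigma^{\pm1}\in\Lambda$ and $\yy(-\tau\sigma^{\pm1})\notin Z$.
\end{itemize}
These conditions exclude only a proper closed subset of $C$. By the second, one
of $p_\theta(g,\bg(\sigma^{\pm1}))$ lies in $L^\times$. So there are
$c\in L^\times$ and $\rho$, with $\yy(\rho)\notin Z$, such that for all choices
of $\ff$ and $\yy$
\begin{equation}\label{const}
p_\theta\bigl(gf,\bar\yy(\rho)\bigr)=c\,p_\theta\bigl(f,\ff(\tau)\bigr).
\end{equation}

Suppose that $\ff(\tau)^\theta$ is neither scalar nor regular for some form
$\ff$. Then $p_\theta(f,\ff(\tau))=f^\theta_i$ for some $i$. Choose $\yy$ with
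$\yy(\rho)^\theta$ non-scalar. By \eqref{const} and $L$-equivalence,
\[
p_\theta\bigl(y,\yy(\rho)\bigr)=(c/g_i^\theta)\,y^\theta_i .
\]
Now use \eqref{const} with the same $\yy$ and any other form $\ff$. We find that
$\ff(\tau)^\theta$ is scalar or $p_\theta(f,\ff(\tau))=f_i^\theta$. In both cases
the two entries with index different from $i$ are equal. So one root kills all
$W$-conjugates of $\ff(\tau)$, contrary to $\ff(\tau)\notin Z$.

By Lemma \ref{connect}, $\ff(\tau)^\theta$ is therefore regular for all forms
$\ff$ and all triangles with apex $\mu$. The same argument applies to the long
word $bu$, using another letter with the same $\mu$. So the triples
$\yy(\rho)^\theta$ in \eqref{const} are regular too.

Now fix $\yy$. Equation \eqref{const}, for $\tau$ and for $1/\tau$, gives the
pole and the zero of the M\"obius map $f^\theta\mapsto\ff(\tau)^\theta$. So it
expresses $\alpha(\ff(\tau))$ in terms of $\bar\yy$ by a formula over $L$ which
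does not depend on the form $\ff$. As $\theta$ varies, $\alpha$ runs through the
orbit of $\alpha_0$ under the stabilizer of $\mu$ in $W$. The span of this orbit
is also stable under $s_{\alpha_0}$, and hence under $W$. So the orbit generates
a subgroup of some finite index $e$ in the character group. We conclude that
\emph{the families $(f,(\ff(\tau)^e)_{\tau})$ attached to the different forms of
$u$ are $L$-equivalent}, where $\tau$ runs over the parameters with
$\ff(\tau)\notin Z$.

It follows that the group of characters $\chi$ with $\chi(\ff(\tau))\in L$ is
$W$-stable. If it is non-zero, it has finite index. Then $\ff(\tau)^e$ lies in
$T(L)$, and so it lies in the finite group $T^W$. Similarly, if a root kills one
of the elements in (2), then all conjugates of that root kill its $e$-th power.
So that element lies in a fixed finite set. By Lemma \ref{fibres}, each of these
events occurs for only finitely many $\tau$.
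\end{proof}

In Proposition \ref{relation}, the algebraic closure of $L(f)$ is independent of
$L(\bg)$ over $L$. So Lemma \ref{regular}(1) shows that, for almost all $\tau$,
condition (b) holds for every $\sigma$ and every triangle.

\begin{lemma}\label{character}
Let $\ff$ be a form of a long word $u$, and let $\theta$ be a triangle. There are
$c\in\widehat K^\times$ and a homomorphism $\psi:k^\times\to\widehat K^\times$,
with kernel contained in $\{\pm1\}$, such that
$p_\theta(f,\ff(\tau))=c/\psi(\tau)$ for almost all $\tau$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{relation} with $b$ long. Put
\[
P_1(t)=p_\theta(f,\ff(t)),\quad P_2(t)=p_\theta(g,\bg(t)),\quad
P_3(t)=p_\theta(gf,\bar\yy(-1/t))^{-1}.
\]
We omit finitely many values of $t$ throughout. Then
$P_1(t_1)P_2(t_2)P_3(t_3)=1$ whenever $t_1t_2t_3=1$. In particular, if one factor
is $0$ then another is $\infty$, and conversely. The values $P_i(t)$ and
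$P_i(1/t)$ are not both in $\{0,\infty\}$, since the corresponding M\"obius map
would be $X^{\pm1}$, contrary to Lemma \ref{regular}(2).

Take a finitely additive probability measure on the abelian group $k^\times$
which is invariant under translations and inversion. Finite sets have measure
zero, and each set $P_i^{-1}\{0,\infty\}$ has measure at most $1/2$. Suppose that
$P_1$ vanishes somewhere. Then the measures of $P_2^{-1}(\infty)$ and
$P_3^{-1}(\infty)$ add up to at least $1$. So both equal $1/2$, and $P_3^{-1}(0)$
has measure zero. Since $P_2$ takes the value $\infty$, the measures of
$P_1^{-1}(0)$ and $P_3^{-1}(0)$ also add up to at least $1$, which is impossible.
By symmetry, no $P_i$ takes the value $0$ or $\infty$.

The relation now shows that $P_1(\tau)/P_1(\kappa\tau)$ is independent of $\tau$.
This ratio defines the homomorphism $\psi$. If $\psi(\kappa)=1$, the M\"obius
maps for $\tau$ and $\kappa\tau$ have the same pole and zero. So $\kappa=\pm1$ by
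Lemma \ref{regular}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} in rank at least two]
Fix a long word $u$ not involving $a_0$, and a form $\ff$ of it. Let
$\psi_\theta$ be the homomorphisms given by Lemma \ref{character}. Let
$\gamma\in U$ be regular and let $\bg$ be any form of $\gamma$. Take
$a_0=\gamma$, and apply Proposition \ref{relation} with $b$ a conjugate of $a_0$.

Lemma \ref{character} applies both to $u$ and to $bu$. Suppose that
$\bg(\sigma)^\theta$ is not scalar. As \eqref{rel} holds for almost all $\tau$,
the homomorphisms attached to $\ff$ and $\bar\yy$ coincide, and
\[
p_\theta\bigl(g,\bg(\sigma^{\pm1})\bigr)=c_\theta\,\psi_\theta(\sigma)^{\mp1}
\]
with $c_\theta\ne0$ independent of $\sigma$. These two values differ, because
$\sigma^2\ne\pm1$. So $\bg(\sigma)^\theta$ is regular.

Since $\bg(\sigma)\ne1$, it is non-scalar on some triangle. Applying Lemma
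\ref{connect} at successive nodes of the Dynkin diagram, we see that it is
regular on all triangles. Thus $m_\sigma\gamma$ is regular for all
$\sigma\in\Lambda$.

Now fix a triangle $\theta=(\mu,\alpha,\beta)$ such that every root is conjugate
to $\alpha$ or $\beta$, and put $\psi=\psi_\theta$. We have
$c_\theta\psi(\sigma)^{\pm1}\in K$, so $c_\theta$ and the values of $\psi$ lie in
$K$. With $x=-g^\theta/c_\theta$, the values of the pole and the zero give
\begin{equation}\label{mob}
\bg(\sigma)^\theta\ \text{ is proportional to }\
\bigl(m_{\psi(\sigma)}(x_i)\bigr)_{i=1,2,3}\qquad(\sigma\in\Lambda).
\end{equation}

Apply this to $m_a\gamma$ for $a\in\Lambda$. Its triple $x$ is
$\kappa_a\,m_{\psi(a)}(x)$ for some scalar $\kappa_a$. If $a',a\oplus a'\in\Lambda$,
then the M\"obius maps $m_{\psi(a')}(\kappa_am_{\psi(a)}(X))$ and
$m_{\psi(a\oplus a')}(X)$ are proportional. Comparing zeros and poles gives
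\[
\kappa_a^2=1,\qquad \psi(a\oplus a')=\psi(a)\oplus\kappa_a\psi(a').
\]
If $\kappa_a=-1$, then symmetry in $a$ and $a'$ leaves only finitely many
possibilities for $\psi(a')$, which is absurd. So $\kappa_a=1$. The same
comparison for $a'=-a$ gives $\psi(-a)=-\psi(a)$. Hence $\psi$ is injective, and
it is a field embedding by Lemma \ref{ring}.

Formula \eqref{mob} is trivial for $\sigma=0$. For $\sigma^2=-1$ it follows from
the formula for $m_a\gamma$. Finally, $\psi$ does not depend on $\gamma$ or
$\bg$, and a suitable choice of $\bg$ turns any given root into $\alpha$ or
$\beta$. This proves the proposition.
\end{proof}

\section{Homomorphisms from classical groups}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{BT} we may assume that $G$ is anisotropic. Suppose first that
$K$ is algebraically closed. The group $\phi(PU)$ is dense, so Proposition
\ref{key} applies to the composite $U\to G'(K)$ and provides an embedding $\psi$.

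Let $u\in U$ be such that the centralizer of $\phi(u)$ is a maximal torus $T$
and $\alpha(\phi(u))\ne\pm1$ for all roots $\alpha$. This is a non-empty open
condition on $\phi(u)$, and it implies that $u$ is regular. Let
$x_\alpha,x'_\alpha$ be given by Proposition \ref{key}. They are distinct and do
not both lie in $\{\pm1\}$. Let $q_u\in k[X]$ be the characteristic polynomial of
left multiplication by $u$ on $A$. Its set of roots is stable under inversion.

\emph{Step 1.} Let $\mathcal B$ be the set of non-constant $B\in k(X)$ with
$B(X)B(1/X)=1$ which have no zero or pole at a root of $q_u$. For
$B\in\mathcal B$ we have $B(u)\in U$ and $\phi(B(u))\in T$. Call $B$ \emph{good}
if, for every root $\alpha$:
\begin{itemize}
\item $B^\psi(x_\alpha)$ and $B^\psi(x'_\alpha)$ are distinct elements of
$K^\times$;
\item $B^\psi(x)\ne\pm1$ for $x\in\{x_\alpha,x'_\alpha\}\setminus\{\pm1\}$.
\end{itemize}
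We claim that for good $B$
\begin{equation}\label{schur}
\alpha\bigl(\phi(B(u))\bigr)=B^\psi(x_\alpha)/B^\psi(x'_\alpha).
\end{equation}

The elements of $\mathcal B$ of degree one are the functions $\pm m_\tau$, and
for them this is Proposition \ref{key}. Let $B$ be good of degree $n\ge2$. For
almost all $a\in k$, the function
\[
B_a=(m_{-B(a)}\circ B)/m_{-a}
\]
lies in $\mathcal B$ and has degree $n-1$, since the zero $a$ and the pole $1/a$
cancel.

We check that $B_a$ is good for almost all $a$. Regard its values as rational
functions of $\psi(a)$. For $x\in\{x_\alpha,x'_\alpha\}\setminus\{\pm1\}$, the
function $B_a^\psi(x)$ is a quotient of functions of degrees $n$ and $1$. If
$\delta\in\{1,2\}$ is the number of such $x$, then
$B_a^\psi(x_\alpha)/B_a^\psi(x'_\alpha)$ is a quotient of functions of degrees
$n\delta$ and $\delta$. So these functions are non-constant, as required.

Put $s=-B(a)$. Then $m_s(B(u))=m_{-a}(u)B_a(u)$, and induction gives
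\begin{equation}\label{online}
\alpha\bigl(\phi(m_sB(u))\bigr)
=m_{\psi(s)}\bigl(B^\psi(x_\alpha)\bigr)\big/m_{\psi(s)}\bigl(B^\psi(x'_\alpha)\bigr).
\end{equation}
This holds for infinitely many $s$, and for almost all of these the element
$m_sB(u)$ is regular. Apply Proposition \ref{key} to one such element. It shows
that the left side of \eqref{online} is a rational function of $\psi(s)$. So
\eqref{online} also holds at $s=0$, which proves \eqref{schur}.

\emph{Step 2.} Let $c\in q_u\,k[X]$. For almost all $t\in k$ the function
\[
B(X)=X\,\frac{1+t\,c(X)}{1+t\,c(1/X)}
\]
is good, because the conditions are open and hold at $t=0$. Also $B(u)=u$. The
term of first order in $t$ in \eqref{schur} therefore gives
\[
c^\psi(x_\alpha)-c^\psi(1/x_\alpha)=c^\psi(x'_\alpha)-c^\psi(1/x'_\alpha).
\]
By linearity this holds for all polynomials in $q_u^\psi K[X]$. Since
$x_\alpha\neq x'_\alpha$, interpolation shows that $x_\alpha$ and $x'_\alpha$ are
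roots of $(X^2-1)q_u^\psi$. Thus \emph{every eigenvalue of $\Ad\phi(u)$ is a
quotient of two roots of $(X^2-1)q_u^\psi$}.

\emph{Step 3.} The last condition defines a proper closed subset of
${}^\psi\UU\times G'$, which contains no fibre of the first projection. It holds
whenever $\phi(u)$ lies in a dense open set. Hence the Zariski closure
$\mathcal H$ of $\{(\psi^0(u),\phi(u)):u\in U\}$ does not contain $1\times G'$.
The group $\mathcal H$ projects onto both factors, and $G'$ is simple and
adjoint. So $\mathcal H\cap(1\times G')=1$, and $\mathcal H$ is the graph of a
surjective morphism ${}^\psi\UU\to G'$. This morphism kills the centre and
induces an isomorphism $\iota:{}^\psi G\to G'$ with $\phi=\iota\circ\psi^0$ on
$PU$. For $\gamma\in\Gamma$, the element $\phi(\gamma)^{-1}\iota(\psi^0\gamma)$
centralizes the dense subgroup $\phi(PU)$. So it is trivial.

\emph{Step 4.} Let $(\psi',\iota')$ be another such pair. Then $\psi$ and $\psi'$
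agree on the traces $\tr\Ad u$ for $u\in U$. Choose $u$ without eigenvalue $-1$
and with $\tr\Ad u\ne\dim G$. The rational function $R(\tau)=\tr\Ad m_\tau(u)$ is
non-constant, as $R(1)=\dim G$, and it satisfies
$R^\psi(\psi\tau)=R^{\psi'}(\psi'\tau)$. If $\psi\ne\psi'$, the additive group of
pairs $(\psi\tau,\psi'\tau)$ is Zariski dense in $K^2$, which gives a
contradiction. So $\psi=\psi'$, and $\iota=\iota'$ by density.

For general $K$, apply the above over $\bar K$. By uniqueness the pair
$(\psi,\iota)$ is fixed by ${\rm Gal}(\bar K/K)$. So $\psi(k)\subset K$ and
$\iota$ is defined over $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The largest semisimple adjoint quotient of $H$ is a product of groups
$\mathcal R_{K_i/K}(G_i)$, with $G_i$ absolutely simple and adjoint. Each induced
homomorphism $\Gamma\to G_i(K_i)$ has dense image. The intersection of their
kernels is a solvable normal subgroup of $\Gamma$, so it is trivial.

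Two non-trivial normal subgroups of $\Gamma$ are dense in $G$. They do not
commute, and so they intersect non-trivially. Hence one of the kernels is
trivial, and Theorem \ref{main} applies to the corresponding factor.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[BT]{BT} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de
groupes alg\'ebriques simples}, Ann. of Math. 97 (1973).

\bibitem[Ch]{Ch} P. Chatterjee, \emph{On abstract homomorphisms of algebraic
groups}, arXiv:1511.06180.

\bibitem[G]{G} W. M. Goldman, \emph{Invariant functions on Lie groups and
Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[GX]{GX} W. M. Goldman and E. Z. Xia, \emph{Ergodicity of mapping class
group actions on ${\rm SU}(2)$-character varieties}, arXiv:0901.1402.

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol,
\emph{The Book of Involutions}, Amer. Math. Soc., 1998.

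\bibitem[M]{M} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie
Groups}, Springer, 1991.

\bibitem[Ra]{Ra} I. A. Rapinchuk, \emph{On linear representations of Chevalley
groups over commutative rings}, arXiv:1005.0422.

\bibitem[RR]{RR} I. A. Rapinchuk and J. Ruiter, \emph{On abstract homomorphisms
of some special unitary groups}, arXiv:2107.07351.

\bibitem[V]{V} A. P. Veselov, \emph{Yang--Baxter maps and integrable dynamics},
Phys. Lett. A 314 (2003).

\bibitem[vdW]{vdW} B. L. van der Waerden, \emph{Stetigkeitss\"atze f\"ur
halbeinfache Liesche Gruppen}, Math. Z. 36 (1933).

\bibitem[W1]{W1} B. Weisfeiler, \emph{On abstract monomorphisms of $k$-forms of
${\rm PGL}(2)$}, J. Algebra 57 (1979).

\bibitem[W2]{W2} B. Weisfeiler, \emph{On abstract homomorphisms of anisotropic
algebraic groups over real-closed fields}, J. Algebra 60 (1979).

\bibitem[W3]{W3} B. Weisfeiler, \emph{Abstract isomorphisms of simple algebraic
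groups split by quadratic extensions}, J. Algebra 68 (1981).

\bibitem[W4]{W4} B. Weisfeiler, \emph{Abstract homomorphisms of big subgroups of
algebraic groups}, in: Topics in the Theory of Algebraic Groups, Notre Dame
Mathematical Lectures, 1982.

\end{thebibliography}
\end{document}
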